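\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}\newcommand{\Q}{\mathbb Q}\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\rm e}}\newcommand{\bx}{\mathbf x}\newcommand{\jj}{\bar\jmath}
\newcommand{\hG}{\widehat\Gamma}\newcommand{\tG}{\widetilde\Gamma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}{Remark}

\begin{document}
\title[Strict convexity in quenched large deviations]{Strict convexity and Gibbs conditioning in quenched large deviations for random walks in random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}{\small {\bf Abstract:}
We consider a uniformly elliptic random walk in an i.i.d.\ environment on $\Z^d$, for any $d\geq2$ and any strength of disorder. We prove that its {\it quenched} rate function is strictly convex outside the conical piece at the origin. For every velocity outside this piece, the entropy variational formula has a unique minimizer, and the environment seen from the conditioned walk converges to it. For i.i.d.\ conductances the conical piece is a point. These results follow from the differentiability of the quenched free energy with respect to all local perturbations of the weights. The proof combines an entropy estimate across scales with a positive temperature version of Reimer's inequality.}
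\end{quote}

\section{Introduction and main results}

\subsection{The model.}
The variational formulas of quenched large deviation theory express the cost of an atypical velocity as a minimum over strategies of the walk. They do not say whether the best strategy is unique, nor whether the cost is strictly convex. The goal of this article is to answer both questions.

Fix $d\geq2$ and let $\mathbb U_d$ be the set of unit vectors of $\Z^d$. Let $\Sigma$ be a compact metric space and let $\P$ be an i.i.d.\ product measure on $\Omega=\Sigma^{\Z^d}$, with shifts $\tau_x$. A {\it potential} is a continuous function $V\colon\Omega\times\mathbb U_d\to\R$ depending on finitely many coordinates. It gives a nearest neighbor path $\gamma$ with $|\gamma|$ steps the weight
$$
w_V(\gamma)=\exp\sum_{k<|\gamma|}V(\tau_{\gamma_k}\omega,\gamma_{k+1}-\gamma_k).
$$
Let $P^{\pi,\omega}_0$ be the law of the walk $(X_n)$ which starts at $0$ and jumps from $x$ to $x+e$ with probability $\pi(\tau_x\omega,e)$, where $\log\pi$ is a potential. We have two models in mind.
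\begin{itemize}
\item {\bf Random walk in random environment (RWRE):} $\pi(\omega,e)=\omega_0(e)$, where $\Sigma$, the support of $\omega_0$, is a compact set of strictly positive probability vectors.
\item {\bf Random conductances:} the edges carry i.i.d.\ conductances from a compact subset of $(0,\infty)$, and $\pi$ is proportional to them.
\end{itemize}
By \cite{Y09,RS11,RSY13}, for almost every $\omega$ the pair empirical measure
$$
\mathcal L_n=\frac1n\sum_{k<n}\delta_{\tau_{X_k}\omega,\,X_{k+1}-X_k}
$$
satisfies a large deviation principle (LDP) on $\mathcal M_1(\Omega\times\mathbb U_d)$. The rate function $\mathfrak I^{\star\star}$ is the lower semicontinuous envelope of a relative entropy. The {\it free energy}
$$
\Lambda(V)=\lim_{n\to\infty}\frac1n\log\sum_{\gamma_0=0,\,|\gamma|=n}w_V(\gamma)
$$
exists almost surely and is deterministic, and $\Lambda(\log\pi+V)=\sup_\mu\{\langle V,\mu\rangle-\mathfrak I^{\star\star}(\mu)\}$. With $\xi(\mu)=\int e\,{\rm d}\mu$, the velocity $X_n/n$ has the rate function
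\begin{equation}\label{contr}
J(x)=\min\{\mathfrak I^{\star\star}(\mu)\colon\xi(\mu)=x\}.
\end{equation}
It is finite for $|x|_1\le1$ and is dual to the {\it effective Hamiltonian} $\overline H(\theta)=\Lambda(\log\pi+\theta\cdot e)$.

\subsection{Main results: Strict convexity and uniqueness of the optimal strategy.}
A walk can lower its velocity by waiting in a trap. This may create a conical piece
$$
\mathcal K=\{x\colon J\mbox{ is affine on }[0,x]\}.
$$
For instance, $J$ vanishes between $0$ and the velocity of a ballistic nestling RWRE. We show that this is the only way in which strict convexity can fail.

\begin{theorem}[Strict convexity]\label{thm1}
Consider either model, in any dimension $d\geq2$. Then $\overline H$ is continuously differentiable on $\{\overline H>\min\overline H\}$. If $|x|_1<1$ and $x\notin\mathcal K$, then $x$ belongs to no nondegenerate segment on which $J$ is affine. For random conductances $\mathcal K=\{0\}$, so $J$ is strictly convex on $\{|x|_1<1\}$.
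\end{theorem}

\begin{theorem}[Quenched Gibbs conditioning]\label{thm2}
In either model, let $|x|_1<1$ and $x\notin\mathcal K$. Then \eqref{contr} has a unique minimizer $\mu_x$. For every neighborhood $\mathcal U$ of $\mu_x$ and all small $\delta>0$, $\P$-almost surely,
$$
\limsup_{n\to\infty}\frac1n\log P_0^{\pi,\omega}\big(\mathcal L_n\notin\mathcal U\,\big|\,|X_n/n-x|<\delta\big)<0.
$$
\end{theorem}

Both theorems follow from a statement about general potentials. Call $V$ {\it massive} if there are $\vartheta\in\R^d$ and $C,\kappa>0$ such that, for all $\omega$ and $n$,
\begin{equation}\label{massive}
\sum_{\gamma_0=0,\,|\gamma|=n}w_V(\gamma)\,\e^{-\vartheta\cdot\gamma_n}\le C\e^{(\Lambda(V)-\kappa)n}.
\end{equation}
This condition expresses that no trap can compete with the free energy.

\begin{theorem}[No first order transition]\label{thm3}
If $V$ is massive, then for every potential $\phi$ the function $b\mapsto\Lambda(V+b\phi)$ is differentiable at $0$.
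\end{theorem}

\begin{remark}
The conductance model includes bond percolation in which closed edges keep an arbitrarily small positive conductance. It does not include the walk confined to the infinite cluster, studied in \cite{BM15}. Our proof uses that two paths passing close to each other can be joined at bounded cost, which fails on the cluster. We also make no claim about uniqueness of minimizers for $x\in\mathcal K$.
\end{remark}

\subsection{Literature review.}
For $d=1$ the shape of $J$ was determined by Greven and den Hollander (\cite{GdH94}) and by Comets, Gantert and Zeitouni (\cite{CGZ00}). In higher dimensions Zerner (\cite{Z98}) and Varadhan (\cite{V03}) obtained the LDP by subadditivity. The method of Kosygina, Rezakhanlou and Varadhan (\cite{KRV06}) led to the variational formulas of Rosenbluth (\cite{R06}), Yilmaz (\cite{Y09}), and Rassoul-Agha and Sepp\"al\"ainen (\cite{RS11}). Berger and Mukherjee (\cite{BM15}, see also \cite{BMO18}) extended them to percolation clusters, and showed that the entropy functional there is not lower semicontinuous. Since minimizers may be singular with respect to $\P$, their uniqueness cannot be read off from the convexity of the entropy.

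For the {\it averaged} rate function, strict convexity near the typical velocity is known under ballisticity assumptions (\cite{PZ09,Y10}). Such information passes to $J$ where the two rate functions agree. This has been shown in certain regimes for $d\geq4$ (\cite{Y11,BMRS23}), but agreement can fail for $d=2,3$ (\cite{YZ10}). Where they differ, the structure of quenched minimizers is listed as an open problem in \cite{RSY17}, already for space-time environments. At zero temperature, the recent manuscript \cite{O26} proves strict convexity and differentiability of the limit shape for planar exponential first passage percolation, and \cite{JRS26} proves differentiability for the planar corner growth model. We do not use these two works.

Several of our tools have a history. Lemma \ref{shape} follows Alexander (\cite{A97}), and Proposition \ref{annealed} is a specification argument in the spirit of Bowen (\cite{B74}). Bounded entropy per scale, as a consequence of polynomial volume growth, is the idea behind \cite{BDKY15}. Lemma \ref{detect} is related to the test function proofs of rigidity in \cite{GP17}. Section 5 uses Kesten's path counting (\cite{K86}), and Step 3 there is inspired by bounds on critical passage times (\cite{C91}). Planting favorable patterns goes back to van den Berg and Kesten (\cite{BK93}). Other positive temperature analogues of Reimer's inequality are studied in \cite{GHZ25}.

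\subsection{Outline.}
If Theorem \ref{thm3} fails, there are two polymer measures with the same free energy and different averages of $\phi$. These {\it phases} are constructed in section 2. Section 3 gives a contradiction when certain averaged partition functions are bounded. In the opposite case we show in section 4 that the finite size corrections to the free energy grow at least like a power of the distance. In section 5 we deduce that, at suitable scales, there are with positive probability {\it highways}, whose gain is as large as these corrections. In section 6 we insert one and the same chain of highways into both phases. Both polymers follow it and are forced to meet, so they have the same average of $\phi$. Section 7 deduces the main results.

\section{Reduction to two competing phases}

Fix a massive $V$ and a potential $\phi$. Subtracting a constant, we assume $\Lambda(V)=0$, so that $\vartheta\neq0$. Condition \eqref{massive} survives a small change of $\vartheta$. We may thus assume $\vartheta\cdot x=c_1t(x)$, where $c_1>0$ and $t$ is a linear form with $t(\Z^d)=\Z$. We call $t(x)$ the {\it level} of $x$.

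Choose $R_0\geq1$ such that $V$ and $\phi$ depend only on $(\omega_x)_{|x|\le R_0}$, and an integer $R$ with $|t(x)|<R/2$ for $|x|\le R_0$. Constants $c,C$ may change from line to line. Points of $\R^d$ are rounded to the lattice when needed.

\subsection{Partition functions.}
For small $|b|$ put $w=w_{V+b\phi}$ and $\Phi=\log w_\phi$. Let $Z(x,y)$ be the total weight of the paths from $x$ to $y$, and let $\Gamma=\log Z$. The normalized weights define the {\it bridge} from $x$ to $y$. Unless stated otherwise $b=0$. With a smaller $\kappa$, uniformly in $\omega$ and $b$,
\begin{gather}
\sum_{\gamma\colon x\to y,\ |\gamma|\geq m}w(\gamma)\le C\e^{c_1t(y-x)-\kappa m},\label{mass}\\
Z(x,y)\geq\e^{-C|x-y|},\qquad Z(x,y)Z(y,z)\le CZ(x,z).\label{super}
\end{gather}
The last bound uses only $Z(y,y)\le C$, so it also holds for paths restricted to a set. For $x\ne y$, paths longer than $C|x-y|$ carry at most a fraction $\e^{-|x-y|}$ of $Z(x,y)$. Hence, up to an error of at most $1$, $\Gamma(x,y)$ depends only on the variables within distance $C|x-y|$ of $x$. We refer to this as {\it locality}.

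\begin{lemma}\label{shape}
There is a convex, positively homogeneous function $\beta_b$ such that, for $z\neq0$,
$$
-C|z|^{3/4}\le\E\Gamma(0,z)+\beta_b(z)\le C,\qquad\P\big(|\Gamma(0,z)-\E\Gamma(0,z)|>s\big)\le2\e^{-cs^2/|z|}.
$$
\end{lemma}
\begin{proof}
Change one variable $\omega_u$. Split a path that comes within $R_0$ of $u$ at its first and last such visits. The middle part contributes a factor in $[1/C,C]$, whatever $\omega_u$ is. Therefore
\begin{equation}\label{infl}
\log Z\mbox{ changes by at most }C\times(\mbox{probability that the path comes within $R_0$ of $u$}).
\end{equation}
The squares of these bounds sum to at most $C|z|$, so concentration follows from \cite[Theorem 6.7]{BLM13}.

The function $G(z)=C-\E\Gamma(0,z)$ is subadditive. Set $\beta_b(z)=\lim G(kz)/k\le G(z)$. For the other bound let $k=\lceil|z|\rceil$ be large and $m=k^{2/3}$. Cut the paths from $0$ to $kz$ of length at most $Ck^2$ into pieces of $m$ steps. Concentration and a union bound produce vectors $z_i$ with
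$$
|z_i|\le m,\qquad\sum z_i=kz,\qquad\sum G(z_i)\le G(kz)+Ck^2m^{-1/2}\log k.
$$
By Carath\'eodory's theorem, $k^{-1}\sum(z_i,G(z_i))$ is a nonnegative combination of $d+1$ of its terms. Rounding the coefficients down gives $G(z)\le G(kz)/k+Ck^{2/3}\log k$. Now iterate.
\end{proof}

Reimer's inequality (\cite{Re00}, and \cite{AGH18} for general product spaces) bounds the probability that $k$ events occur on disjoint sets of coordinates by the product of their probabilities. We use it in the following form.

\begin{lemma}\label{soup}
Let $\mathcal A$ be a set of paths and $u>0$. Given $\omega$, take $k$ independent Poisson processes on $\mathcal A$ with intensity $w/u$. The probability that one can pick a path from each, with weights depending on pairwise disjoint sets of variables, is at most $\big(\E[1-\e^{-w(\mathcal A)/u}]\big)^k$. The same holds conditionally on some of the variables, with disjointness required only of the others.
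\end{lemma}
\begin{proof}
Take independent standard exponential marks $U^i_\gamma$, and let $\gamma$ be present in the $i$-th process if $w(\gamma)\geq uU^i_\gamma$. For fixed marks, apply Reimer's inequality to the events that the processes are nonempty. Then average over the marks, which are independent for different $i$.
\end{proof}

By \eqref{mass}, $\beta_b(z)\geq\kappa|z|-c_1t(z)$. So
$$
f(b)=-\min_{t(z)=1}\beta_b(z)
$$
is a finite convex function, and $\beta_b+f(b)t\geq0$ on $\R^d$. Summing the bounds of Lemma \ref{shape} over $|z|\le n$ gives
\begin{equation}\label{fLambda}
\Lambda\big(V+b\phi-f(b)t(e)\big)\le0.
\end{equation}
Moreover $f(0)=0$. If $f(0)>0$, then $Z$ grows exponentially in some direction, so $\Lambda(V)>0$. If $f(0)<0$, take $\phi\equiv1$. Then $\beta_b\geq0$ for some $b>0$, which gives $\Lambda(V)+b\le0$. We fix $v$ with $t(v)=1$ and $\beta_0(v)=0$.

\begin{theorem}\label{core}
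The one-sided derivatives $m_-\le m_+$ of $f$ at $0$ are equal.
\end{theorem}

\subsection{The ensembles.}
For large $N$ we define three ensembles $-,0,+$, with $b=-N^{-1/10}$, $0$, $N^{-1/10}$ respectively. Choose integers $n\in[N,2N]$ and $a\in[N/4,N/2]$ uniformly. Let $Z$ be the weight of all paths from $0$ to $\{t=n\}$, and let $P$ be the normalized {\it polymer measure}. Let $\nu$ be the joint law of $(n,a,\omega,\gamma)$. Expectations are written $P[\cdot]$ and $\nu[\cdot]$. By Lemma \ref{shape}, $|\log Z-nf(b)|\le N^{4/5}$ in mean and with probability $1-O(N^{-10})$. Shifting $n$ or $a$ by $o(N)$ changes the law by $o(1)$ in total variation.

Let $\sigma_a$ be the first time at which $t(\gamma)\geq a$, and from now on let $X_a=\gamma_{\sigma_a}$. Let $x_a$ be the first point of $\gamma$ with level at least $a-R$, and $y_a$ the last point with level at most $a+R$. Let $T_a$ be the number of steps between these visits. Let $N_a\geq1$ be the number of visits to $\{|t-a|\le R\}$.

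\begin{lemma}\label{pure}
\begin{itemize}
\item[(i)] As $N\to\infty$, $T_a$ is tight and $N_a$ is uniformly integrable.
\item[(ii)] For each $\eps>0$ there is $\ell_0$ such that in the ensembles $\pm$, for large $N$ and $\ell_0\le\ell\le N/4$,
$$\nu\big(|\Phi(\gamma[\sigma_a,\sigma_{a+\ell}])-m_\pm\ell|>\eps\ell\big)\le\eps.$$
\item[(iii)] $\nu[N_a;T_a\geq T]\le CT^{-1}\log^2N+CN^{-1/5}$ for all $T\geq1$.
\end{itemize}
\end{lemma}
\begin{proof}
Paths longer than $CN$ are negligible. Fix $\eps$, and $b_1>0$ with $f(\pm b_1)\le\pm b_1m_\pm+b_1\eps/2$. For large $L$ cut $\gamma$ into {\it legs} at the times $\sigma_{iL}$. A leg is {\it long} if it has more than $C'L$ steps, where $C'$ is large. It is {\it irregular} if it is long, or descends $\eps L$ below its starting level, or has $\Phi/L\notin[m_--\eps,m_++\eps]$. Let $\Pi$ be the total length of the irregular legs.

Call a site bad if, for some $y,z$ within $C'L$ of it and some $b'\in\{0,\pm b_1\}$, the local version of $\Gamma(y,z)$ at $b'$ exceeds $f(b')t(z-y)+L^{2/3}$. This has probability at most $\e^{-L^{1/4}}$. By \eqref{mass} and the exponential Chebyshev inequality, the irregular legs from a good site have weight at most $\e^{-c(\eps)L}$ at $b=0$. Hence, for some $\kappa'(\eps)>0$, the sum of $w_V\e^{\kappa'\Pi}$ over the legs from a given site is at most $\e^{2L^{2/3}}$ if the site is good. It is at most $\e^{CL}$ for any site, and for the final leg.

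With high probability no path has $k=N/L^2$ legs starting at bad sites. Indeed, there are at most $(CL^2)^{dk}$ choices of these sites, and by locality $ck$ of the corresponding events are independent. So $\sum_\gamma w\,\e^{\kappa'\Pi}\le\exp(CNL^{-1/3})$. Since $Z=\e^{o(N)}$, we get $\nu[\Pi]\le\eps N$ for large $L$ and $N$.

We have $T_a\le3C'L$ unless a leg starting within $2L$ of level $a$ is long, or a leg starting above $a+R$ descends to that level. This excludes at most $C(\eps N+\Pi)$ values of $a$. Long legs contribute at most $C\eps$ to $\nu[N_a]$, and the others contribute a bounded amount to $N_a$. This proves (i).

In the ensemble $+$, convexity of $\log Z$ in $b$ and $f(b)\geq m_+b$ give $\nu[\Phi-m_+n]\geq-2N^{9/10}$. The positive parts of $\Phi({\rm leg})-m_+L$ sum to at most $C(\eps N+\Pi)$. So their absolute values sum to at most $C\eps N$ in mean. This implies (ii) for $\ell\gg L$. The ensemble $-$ is symmetric.

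For (iii) we may assume $T\geq\log^2N$. Among the time intervals from $x_a$ to $y_a$ with $T_a\geq T$, select disjoint ones covering a third of their union. If they have total duration $s$, then their number is $k\le s/T$, and $\sum_aN_a1_{\{T_a\geq T\}}\le Cs$. Use \eqref{mass} on these intervals and Lemma \ref{shape} between them. With probability $1-O(N^{-10})$, the paths with given $s,k$ weigh at most
$$
N^{Ck}\exp\big(nf(b)-\kappa s+C\sqrt{Nk}\log N\big).
$$
This is less than $\e^{-\kappa s/2}Z$ once $s\geq CNT^{-1}\log^2N+CN^{4/5}$.
\end{proof}

\subsection{Inserting a slab.}
For a large constant $C_0$ and $q\geq1$, the function $g_q(z)=C_0+\|\Gamma(0,z)^-\|_q$ is subadditive on $\R^d$. Put
$$h_q(\ell)=\sup_{0\le\ell'\le\ell}g_q(\ell'v).$$
By Lemma \ref{shape}, $h_q(\ell)=O(\ell^{3/4})$. Let $\Gamma^\circ(x,y)$ be the infimum of $\Gamma(x,y)$ over all values of the variables outside the slab $\{t(x)+R\le t\le t(y)-R\}$. Cut $[0,\ell v]$ into pieces whose length is a small multiple of their distance to the nearer endpoint. Locality gives
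\begin{equation}\label{cross}
\|\Gamma^\circ(0,\ell v)^-\|_q\le C\sum_{0\le j\le\log_2\ell}h_q(2^{-j}\ell).
\end{equation}

Let $z\in\Z^d$ with $t(z)=\ell$ large and $|z|\le C\ell$, and let $\zeta$ be an independent environment. We {\it insert} $\zeta$ at level $a$ by setting $\omega'_x=\omega_x$ for $t(x)<a$, $\omega'_x=\zeta_x$ for $a\le t(x)<a+\ell$, and $\omega'_x=\omega_{x-z}$ otherwise. Let $Z'$ be the partition function of $(n+\ell,\omega')$ and let $\Delta=\log(Z'/Z)$. Since $\omega'$ has law $\P$, telescoping in $n$ gives
\begin{equation}\label{meanzero}
|\nu[\Delta]|\le C\ell N^{-1/10}.
\end{equation}
Splitting paths at $x_a$ and $y_a$ yields, with the same outer factors $Z^\pm$,
\begin{equation}\label{split}
Z=\sum_{x,y}Z^-(x)Z(x,y)Z^+(y),\qquad Z'=\sum_{x,y}Z^-(x)Z'(x,y+z)Z^+(y).
\end{equation}

\begin{lemma}\label{insert}
For $\ell\le CN^{1/20}$ we have
\begin{equation}\label{two}
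\e^\Delta\geq cP\big[\e^{\Gamma^\circ(x_a,x_a+z)-CT_a}\big],\qquad\e^\Delta\geq P\big[\e^{-C\ell N_a}\big],
\end{equation}
and $\nu[|\Delta|]\le2\E\Gamma^\circ(0,z)^-+C\log^3N$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{split}, \eqref{super} and $Z(x_a,y_a)\le C$. For the second, replace each step between $\{t<a\}$ and $\{t\geq a\}$ by a fixed route of length at most $C\ell$ through the new slab. This map is injective. Averaging the two bounds and using Jensen's inequality,
$$\nu[\Delta^-]\le\E\Gamma^\circ(0,z)^-+C\nu[T_a\wedge\ell N_a]+C.$$
Conclude by Lemma \ref{pure}(iii) and \eqref{meanzero}.
\end{proof}

\section{The averaged partition function}

Let $A(n)$ be the expected weight of the paths from $0$ to level $n$ that stay in $\{0\le t\le n\}$. Join two such paths by a fixed path whose level increases strictly, by $n_0\geq R$ in total. This shows
\begin{equation}\label{Asuper}
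A(n+m+n_0)\geq cA(n)A(m).
\end{equation}

\begin{prop}\label{annealed}
If $A$ is bounded, then $m_-=m_+$.
\end{prop}
\begin{proof}
Let $A^\pm_\eps(\ell)$ be the contribution to $A(\ell)$ of $\{|\Phi-m_\pm\ell|\le\eps\ell\}$. We claim that $A^\pm_\eps(\ell)\geq c$ for $\ell\geq\ell_0(\eps)$, with $c$ independent of $\eps$.

Fix $\ell$, and consider the $k\sim N/4\ell$ levels $a_i=a_0+i\ell$ in $[N/4,N/2]$. Call $i$ pure if $T_{a_i},T_{a_{i+1}}\le L$ and the path from $y_{a_i}$ to $x_{a_{i+1}}$ has $|\Phi-m_\pm\ell|\le\eps\ell/2$. By Lemma \ref{pure} there are $L$, independent of $\eps$, and $a_0$ such that half of the $i$ are pure with $\nu$-probability at least $1/2$.

At both levels of every pure $i$, delete the part of the path from $x_a$ to $y_a$. Each deleted part contributes a factor at most $C(L)$. The parts before the first deletion and after the last contribute $\e^{o(N)}$ with high probability, and so does the field $b$. The other parts depend on disjoint slabs. After a bounded extension at each end, they are counted by $A$, and by $A^\pm_\eps(\ell)$ for pure $i$. Their expected total weight is thus at most $N^CC^kA_\eps^\pm(\ell)^{k/2}$. Since $Z=\e^{o(N)}$, Markov's inequality proves the claim as $N\to\infty$.

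Now fix $K$ and $\eps<(m_+-m_-)/3K$. For $0<j<K$, join a path counted by $A^+_\eps(j\ell)$ to one counted by $A^-_\eps((K-j)\ell)$. For large $\ell$, different $j$ give disjoint ranges of $\Phi$. Hence $A(K\ell+n_0)\geq c(K-1)$ for every $K$, which is impossible.
\end{proof}

{\it Until the end of section 6 we assume that $A$ is unbounded.} Let $Z^u$ be the partition function after $\omega_u$ is replaced by an independent copy.

\begin{lemma}\label{site}
There is $c>0$ such that in the ensemble $0$, for all large $N$, with probability at least $c$ some site $u$ of level $a$ has $Z^u\le(1-c)Z$.
\end{lemma}
\begin{proof}
Put $D_u=\log(Z^u/Z)$. By \eqref{infl}, $|D_u|\le C$ and $\sum_{t(u)=a}|D_u|\le CP[N_a]$. Suppose that the lemma fails. By symmetry and uniform integrability, along a subsequence,
$$\nu\Big[\sum_{t(u)=a}D_u^2\Big]\le C\nu\big[\max_uD_u^-\cdot P[N_a]\big]\to0.$$
By the Efron--Stein inequality, for any fixed $z$ the variance of $\Delta$ with respect to $\zeta$ then tends to $0$ in probability.

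By \eqref{Asuper} and \eqref{mass} there are $z$ with $\ell=t(z)$ arbitrarily large, $|z|\le C\ell$ and $\E\e^{\Gamma^\circ(0,z)}\geq\e^{c\ell}$. The variable $Y=P[\e^{\Gamma^\circ(x_a,x_a+z)};T_a\le L]$ is at most $\e^{C\ell}$. On $\{P(T_a\le L)\geq1/2\}$ its mean over $\zeta$ is at least $\e^{c\ell}/2$, so it exceeds $\e^{c\ell}/4$ with probability bounded below. By \eqref{two} and the vanishing variance, $\Delta\geq c\ell-CL$ on this event, up to probability $o(1)$. Everywhere else $\Delta\geq-C\ell P[N_a]$. Choose $L$ by Lemma \ref{pure}(i), and then $\ell$ large. We obtain $\nu[\Delta]\geq c\ell/2$, contradicting \eqref{meanzero}.
\end{proof}

\section{Polynomial growth of the corrections}

\begin{prop}\label{poly}
There is $c>0$ such that $h_1(\ell)\geq\ell^c$ for all large $\ell$.
\end{prop}

We work in the ensemble $0$ with $\ell=8^{\jj}$ and $N=\ell^{20}$. The {\it $j$-cells} are the intervals of levels $a+8^j[k,k+1)$. Choose a level $s$ uniformly in $[a,a+\ell)$, and let $I_j$ be the $j$-cell containing it. For each $j$ choose offsets $o_j,o_j'$ uniformly in $[0,8^{j-1})$. These choices are independent of everything else. All conditional laws below are also conditioned on $n,a,s$ and the offsets. We only use $j_0<j\le\jj$, where $j_0$ is a large constant.

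Consider a $j$-cell $I=[a',a'+8u)$, where $u=8^{j-1}$.
\begin{itemize}
\item Its {\it pins} are $\bx=(x,y)=(X_{a'+o_j},X_{a'+5u+o_j'})$. The {\it inner path} runs between these two hitting times. The rest of $\gamma$ is the {\it outer path}.
\item Its {\it core} $\eta$ consists of the variables with level in $[a'+3u,a'+4u)$. We call $j$ {\it central} if $s$ lies in this range for $I=I_j$. The range is then $I_{j-1}$.
\item $G=G(\eta)$ is the logarithm of the total weight of the inner paths with pins $\bx$.
\item There is {\it no return} if the outer path does not come within $R_0$ of the core. By Lemma \ref{pure}(i) this has probability close to $1$ for large $j$.
\end{itemize}
Fix the variables outside the core. Let $Z^\bx(\eta)$ be the weight of the paths with pins $\bx$ and no return. It is a constant multiple of $\e^{G(\eta)}$. Put $P_\eta(\bx)=Z^\bx(\eta)/Z(\eta)$ and $\bar P(\bx)=\int P_\eta(\bx)\P({\rm d}\eta)$. The cell is {\it $B$-localized} if there is no return and $P_\eta(\bx)\geq1/B$.

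We compare two conditional laws of the core. Let $\mathcal F_k$ be generated by the variables of level less than $k$. Put $p_\eta(\bx)=\nu(\bx\,|\,\mathcal F_{a'+8u})$ and $\bar p(\bx)=\int p_\eta(\bx)\P({\rm d}\eta)$. Set
$$
\rho({\rm d}\eta)=\frac{P_\eta(\bx)}{\bar P(\bx)}\P({\rm d}\eta),\qquad\lambda({\rm d}\eta)=\frac{p_\eta(\bx)}{\bar p(\bx)}\P({\rm d}\eta).
$$
The first is the law given all other variables and an outer path with no return. The second is the law given only the pins and the other variables in $\mathcal F_{a'+8u}$. We show that a fluctuation of $G$ under $\rho$ spreads out $G$ under $\lambda$ at most larger scales, and that this spread passes back to $\rho$.

\subsection{Comparison of the two laws.}

\begin{lemma}\label{transfer}
For all $B,\eps$ there is $B_1$ such that, for all but $\eps\jj$ values of $j$,
$$\nu\big(I_j\mbox{ is $B$-localized and }\tfrac{{\rm d}\rho}{{\rm d}\lambda}(\eta)>B_1\big)\le4\eps.$$
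\end{lemma}
\begin{proof}
{\bf Step 1: Entropy per scale.}
Let $\iota(k)$ be the conditional mutual information $\mathsf I(X_a;\omega\,|\,\mathcal F_{a+k})$, averaged over $n$ and $a$. It is nonincreasing in $k$ and at most $C\log N$. Write $\mathcal F=\mathcal F_{a'+8u}$. Given $y$ and $\mathcal F$, the pin $x$ is independent of $\omega$. By the chain rule,
$$
\begin{aligned}
\mathsf I(x;\mathcal F\,|\,\mathcal F_{a'+3u})&=\mathsf I(x;\omega\,|\,\mathcal F_{a'+3u})-\mathsf I(x;\omega\,|\,\mathcal F),\\
\mathsf I(y;\omega\,|\,x,\mathcal F)&=\mathsf I(y;\omega\,|\,\mathcal F)-\mathsf I(x;\omega\,|\,\mathcal F).
\end{aligned}
$$
On average both are at most $\iota(8^{j-1})-\iota(8^j)+o(1)$. These bounds sum to $C\jj$, so they are at most $C/\eps$ for all but $\eps\jj$ values of $j$. Fix such a $j$. The two corresponding log-likelihood ratios are then bounded in $L^1$.

Let $p_0(x)=\nu(x\,|\,\mathcal F_{a'+3u})$ and $p_\eta(x)=\sum_yp_\eta(x,y)$. Call $(\eta,\bx)$ {\it admissible} if
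$$
B_2^{-1}p_0(x)\le p_\eta(\bx)\le p_\eta(x)\le B_2p_0(x)\quad\mbox{and}\quad P(x\,|\,y)\geq1/B.
$$
Given $\bx$, this condition is $\mathcal F$-measurable. In a localized cell $P(x\,|\,y)$ and $P(y\,|\,x)$ are at least $1/B$. So for large $B_2$ the cell is localized but not admissible with probability at most $\eps$.

{\bf Step 2: Counting pins.}
Fix the variables outside the core. Choose $z_0$ with $\P(Z<z_0)\le\eps\le\P(Z\le z_0)$. We claim that
\begin{equation}\label{count}
\sum_\bx Q(\bx)\le C(B,\eps),\qquad Q(\bx):=\P\big(\eta\colon(\eta,\bx)\mbox{ admissible},\ Z^\bx(\eta)\geq z_0/B\big).
\end{equation}
For given $\eta$, each $x$ belongs to at most $B_2^2$ admissible pairs. Among the pairs counted in \eqref{count}, keep one for each $x$, and let $m(\eta)$ be the number kept.

For a site $z$ within $3R_0$ of the core, consider the paths from $0$ to $z$ that stay below the level of the right pin. Let $P_z(x)$ be the fraction of their weight with left pin $x$. Call a path with pins $\bx$ {\it tethered} if $P_z(x)\geq1/2B$ at all such sites of its inner path. Decompose at the last site where this fails. Given $y$, the untethered paths through $x$ have probability at most $1/2B$. So tethered paths carry at least half of $Z^\bx$.

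Moving $z$ by a bounded distance changes $P_z(x)$ by a bounded factor. Hence a path sharing a core variable with a tethered path through $x$ visits $\{z\colon P_z(x)\geq1/CB\}$. Decomposing at the last visit, a path conditioned on its right pin $y'$ does so with probability at most $CB\,P(x\,|\,y')$. These bounds sum over $x$ to at most $CB$. Conditioning further on the left pin and on being tethered costs a factor $2B$. Thus two independent tethered paths, with pins uniform among the $m$ pairs, share a core variable with probability at most $CB^2/m$.

Take $k$ Poisson processes of paths from $0$ to level $n$, with intensity $Bw/z_0$. The tethered paths of each of the $m$ pairs have intensity at least $1/2$. We thin them to intensity exactly $1/2$. If $m\geq C'B^2k^2$, then with probability at least $1/2$ we can pick one path from each process with no core variable shared. Lemma \ref{soup} gives
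$$\P(m\geq C'B^2k^2)\le2(1-\eps\e^{-B})^k,$$
which proves \eqref{count}.

{\bf Step 3: Conclusion.}
Besides the event of Step 1, discard the following three events.
\begin{itemize}
\item $Z<z_0$.
\item $(\eta,\bx)$ is admissible, but $\lambda(\eta'\colon(\eta',\bx)\mbox{ admissible},\ G(\eta')\geq G(\eta))<\eps$.
\item There is no return and $\bar P(\bx)<\eps'Q(\bx)$.
\end{itemize}
Each has probability at most $\eps$. For the last one this follows from \eqref{count} if $\eps'$ is small. In the remaining localized configurations $Z^\bx(\eta)\geq z_0/B$, so $Q(\bx)\geq\eps\bar p(\bx)/(B_2p_0(x))$. Therefore
$$
\frac{{\rm d}\rho}{{\rm d}\lambda}(\eta)\le\frac{\bar p(\bx)}{\bar P(\bx)p_\eta(\bx)}\le\frac{B_2^2}{\eps\eps'}.\qedhere
$$
\end{proof}

\subsection{Detecting a modification.}
Write $G_j,\lambda_j,\rho_j$ for the objects of $I_j$, and $G'$ for $G(\eta')$. For $\Delta\geq0$ put
$$
\Psi_j(\Delta)=\min\big\{\lambda_j(G_j\le G'<G_j+\Delta),\ \lambda_j(G_j-\Delta<G'\le G_j)\big\}.
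$$
A {\it modification of size $\Delta$ below scale $i$} is a random configuration $(\omega^*,\gamma^*)$, defined on some event, with the following properties. The size $\Delta$ may be random.
\begin{itemize}
\item Given $n,a,s$ and the offsets, its law on that event is at most $C\nu$.
\item For every central $j>i$, it differs from $(\omega,\gamma)$ only in the core and inner path of $I_j$.
\item It moves all these $G_j$ by at least $\Delta$, in the same direction.
\end{itemize}

\begin{lemma}\label{detect}
For such a modification and any $\delta>0$ there is a random $k_i$, with $\nu(k_i\geq k)\le C\e^{-ck}$ uniformly in $i$ and $\jj$, such that on the event where the modification is defined,
$$\sum_{i<j\le i+k,\ j\ {\rm central}}\Psi_j(\Delta)\le\delta k\qquad\mbox{for all }k>k_i.$$
\end{lemma}
\begin{proof}
For any cell put $U(I)=\lambda(G'<G)+\frac12\lambda(G'=G)$. Let $I^-$ be the preceding cell, and set
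$$\Xi_j=1_{\{j\ {\rm central}\}}\big(U(I_j)-U(I_j^-)\big).$$
Fix the configuration and view $\Xi_j$ as a function of $s$. By telescoping, its average over a $j'$-cell with $j'\geq j$ is at most $8^{j-j'}$ in absolute value. Reveal $I_{\jj},I_{\jj-1},\dots$ in turn. The martingale increment of $\sum_{i<j\le i+k}\Xi_j$ at scale $j'$ is at most $C\min(1,8^{i+k-j'})$, and it vanishes for $j'<i$. By Azuma's inequality this sum exceeds $\delta k/4$ in absolute value with probability at most $C\e^{-ck}$. The same holds for the modified configuration.

For central $j$ the modification changes neither $\lambda_j$ nor $U(I_j^-)$. It moves $U(I_j)$ by at least $\Psi_j(\Delta)/2$, always in the same direction. Comparing the two sums proves the lemma.
\end{proof}

\begin{lemma}\label{base}
There are $c_0,B>0$ and an event $\mathcal G$ of probability at least $c_0$ on which a modification of size $c_0$ below scale $j_0$ is defined, and at least $c_0\jj$ values of $j$ are central with $I_j$ being $B$-localized.
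\end{lemma}
\begin{proof}
Suppose that $t(u)=s$ and $Z^u\le(1-2c)Z$, as in Lemma \ref{site}. Let $w^u$ be the modified weight. Condition $w^u(\gamma)/w(\gamma)$ under $P$ on the outer paths of the $I_j$, for decreasing central $j$, and finally on the whole path. This gives a nonnegative martingale with mean at most $1-2c$. With probability at least $c$ it never exceeds $1-c$.

On that event $\gamma$ passes within $R_0$ of $u$. If also $T_s\le L$, then $|u-X_s|\le L+R_0$, and no outer path comes near $u$ when $j_0$ is large. The martingale is then the factor by which $\e^{G_j}$ changes.

So on $\{T_s\le L\}$ we keep $\gamma$ and resample a uniformly chosen site of level $s$ within $L+R_0$ of $X_s$. This changes $w(\gamma)$ and $Z$ by bounded factors, so the new law is at most $C\nu$. For large $L$, with probability bounded below it lowers all central $G_j$ by $c$. The same remains true if we require that $s$ belongs to the set $\mathcal S$ of levels $k$ at which the realized value of $X_k$ has $P$-probability at least $1/B_0$. Indeed, the other values of $X_s$ near $u$ have total probability at most $C(L)/B_0$.

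The density of $\mathcal S$ in $I_j$ is a bounded martingale as $j$ decreases. On $\{s\in\mathcal S\}$ it stays above $c'$, except with probability $c'$. Its squared increments have bounded expected sum. So for all but $o(\jj)$ values of $j$, all eight subcells of $I_j$ have density at least $c'/2$. By the law of large numbers for the digits of $s-a$ and for the offsets, a positive fraction of the $j$ are central with both pin levels in $\mathcal S$. Finally, for each $j$, the probability of having both pin levels in $\mathcal S$ and no return, without being $B$-localized, is at most $B_0^2/B$. Take $B$ large and use Markov's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{poly}.}
Fix $c_0,B$ as in Lemma \ref{base}, and a small $\eps$. For central $j>i$, let $P_{ij}$ be the $P$-probability, given the pins of $I_j$, that $I_i$ has its realized pins and that the inner path of $I_j$ makes no return to the core of $I_i$. Then $G_j-G_i+\log P_{ij}$ does not depend on that core.

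Call $I_i$ {\it anchored} if it is $B$-localized and all $P_{ij}\geq1/B_3$. There are at most $B$ localized pairs of pins. For each of them, stop the martingale of its conditional probabilities given the successive outer paths when it falls below $1/B_3$. This shows that $I_i$ is localized but not anchored with probability at most $B/B_3$. We take $B_3=B/\eps$.

For each $i$ with no return, resample the core of $I_i$ from $\rho_i$, and then the inner path. This preserves $\nu$. Put $\Delta_i=(|G_i^*-G_i|-\log B_3)^+$ if $I_i$ is anchored both before and after, and $\Delta_i=0$ otherwise. On $\{\Delta_i>0\}$ this is a modification of size $\Delta_i$ below scale $i$. All these modifications start from the original configuration and are conditionally independent. Put $\Delta_{j_0}=c_0$.

Given the outer path of $I_j$ and the variables outside its core, choose an interval of minimal length $D_j\geq1$ such that
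$$\rho_j(\mbox{anchored, and $G$ is not in the interval})\le\eps.$$
Cut it into $2M$ equal parts, and restrict $\rho_j$ to $\{{\rm d}\rho_j/{\rm d}\lambda_j\le B_1\}$. Outside a set of mass $2\eps$, the realized $G_j$ has restricted mass at least $\eps/2M$ weakly on each side of it, within its own part. Lemma \ref{transfer} therefore shows that, for all but $\eps\jj$ values of $j$ and up to probability $8\eps$, a localized $I_j$ is anchored and satisfies
\begin{equation}\label{useful}
\Psi_j(D_j/M)\geq c_2:=\eps/(2MB_1).
\end{equation}
If $I_j$ is anchored, then by minimality of $D_j$, with conditional probability at least $\eps$,
\begin{equation}\label{spread}
D_j\le\max\{1,\,3(\Delta_j+\log B_3)\}.
\end{equation}
Call $j$ {\it successful} if it is central and \eqref{useful} and \eqref{spread} hold. For small $\eps$, the expected number of successful $j$ on $\mathcal G$ is at least $\eps c_0^2\jj/2$. Choose $M$ so large that \eqref{spread} implies $D_j\le M\Delta$ whenever $\Delta\geq\max(c_0,\Delta_j/2)$.

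Start from $i=j_0$, and move repeatedly to the first $j>i$ with $\Delta_j>2\Delta_i$. Let $\mathsf n$ be the number of scales visited. Every successful $j$ that is passed over after $i$ has $\Psi_j(\Delta_i)\geq c_2$. By Lemma \ref{detect}, on $\mathcal G$ the number of successful scales is at most
$$
(k+1)\mathsf n+\sum_ik_i1_{\{k_i>k\}}+\delta\jj/c_2\qquad\mbox{for every }k.
$$
Take $\delta$ small and then $k$ large. We get $\nu[\mathsf n]\geq c\jj$. So with probability at least $c$, some $\Delta_j$ exceeds $2^{c\jj}$.

For that $j$ the resampling changes $\log Z$ by at least $2^{c\jj}-\log B$, because both configurations are localized. For each fixed $j$, both environments have law $\P$, and they agree outside the levels $[a,a+\ell)$. They thus arise from one environment of size $n-\ell$ by inserting a slab, with $z=\ell v+O(1)$. Lemma \ref{insert}, \eqref{cross} and Markov's inequality give
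$$
c\le C\jj\big(2^{-c\jj}(\jj\,h_1(\ell)+\jj^{\,3})+\ell/N\big).
$$
Hence $h_1(8^{\jj})\geq2^{c'\jj}$ for large $\jj$, and $h_1$ is monotone.\qed

\section{Regular scales and highways}

\subsection{Regular scales.}
We now index scales by an energy $r\in\{r_0,2r_0,4r_0,\dots\}$, with $r_0$ a large constant, and write $g=g_q$. Let $\ell(r)=\sup\{\ell\colon h_q(\ell)\le r\}$. Let $W(r)$ be the convex hull of those $x\in\{t=0\}$ for which there is $\ell'<\ell(r)$ with $g(\ell'v+\lambda x)\le r$ for all $|\lambda|\le1$. Subadditivity gives $\ell(2r)\geq2\ell(r)$ and $W(2r)\supset2W(r)$. With Carath\'eodory's theorem it also gives
\begin{equation}\label{cheap}
g(\ell'v+x)\le Cr\qquad\mbox{for }x\in W(r),\quad d\ell(r)\le\ell'\le3d\ell(r).
\end{equation}
The set $W(r)$ lies between the balls of radii $cr$ and $C\ell(r)$ in $\{t=0\}$. By Lemma \ref{shape} and Proposition \ref{poly}, $r^{5/4}\le\ell(r)\le r^C$ for large $r$. Thus ${\rm vol}(r):=\ell(r)|W(r)|$ is $o(r^{\alpha/2})$ for some $\alpha\geq1$ that does not depend on $q$. We now fix $q$ large, depending on $\alpha$ and the model.

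Call $r$ {\it regular} if ${\rm vol}(r')\geq(r'/r)^\alpha{\rm vol}(r)$ for all scales $r'\le r$. Call it {\it very regular} if this holds with $\alpha/2$. The running minima of ${\rm vol}(r)r^{-\alpha/2}$ give infinitely many very regular scales. If $r$ is very regular, then minimizing ${\rm vol}(r')r'^{-\alpha}$ over $r'\le2^{-m}r$ gives a regular scale
\begin{equation}\label{rm}
r_m\in[4^{-m}r,2^{-m}r].
\end{equation}
At a regular scale, $\ell(\delta r)\geq\delta^\alpha\ell(r)$ and, by convexity and symmetry, $W(\delta r)\supset c\delta^\alpha W(r)$.

We use {\it rescaled coordinates}. The first basis vector $e_1$ stands for $\ell(r)v$, and the unit ball of $e_1^\perp$ stands for the John ellipsoid of $W(r)$. We call $x_1$ the time of $x$. We write $\mathsf B(K)$ for the rescaled ball of radius $K$, and $\hG=\Gamma/r$, $\hG^\circ=\Gamma^\circ/r$. A subscript restricts the paths to a set. A lattice step has rescaled length $O(1/r)$. A rescaled unit vector has lattice length at most $C\ell(r)$. Powers of $\ell(r)$ are $\e^{o(r)}$, so sums over endpoints may be replaced by maxima.

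By \eqref{mass}, Lemma \ref{shape} and $\beta_0\geq0$, for fixed $K,\eps$ the following holds with probability $1-o(1)$:
\begin{equation}\label{NB}
\mbox{paths between points of $\mathsf B(K)$ that go back in time by $\eps$ have weight at most }\e^{-c\ell(r)}.
\end{equation}

\begin{lemma}[Connectors]\label{conn}
Let $\delta\le1$ be dyadic and let $r$ be large and regular. There are $s_\delta\in[c\delta^\alpha,C\delta]$ and $\rho_\delta=c'\delta^\alpha\le s_\delta/20$ such that
$$
\big\|\max\{\hG(x,y)^-\colon x\in\mathsf B(\rho_\delta),\ y\in s_\delta e_1+\mathsf B(\rho_\delta)\}\big\|_q\le C\delta.
$$
Moreover $\|\hG^\circ(0,se_1)^-\|_q\le C(s^{1/\alpha}+s)+o(1)$.
\end{lemma}
\begin{proof}
Put $\delta_j=2^{-j}\delta$ and $u_j=2d\ell(\delta_jr)/\ell(r)\le2d\delta_j$. By \eqref{cheap}, $g\le C\delta_jr$ on $u_je_1+\mathsf B(c\delta_j^\alpha)$. Let $x^j$ be the point nearest to $x$ in a net of mesh $c\delta_{j+1}^\alpha/2$, with $x^0=0$. Stop when $\delta_jr=r_0$, where the mesh has bounded lattice length. Join $x$ to $\sum_{i\geq1}u_ie_1$ through the points $x^j+\sum_{i>j}u_ie_1$. At stage $j$ there are at most $C2^{2d\alpha j}$ possible links. The worst of them costs at most $C\delta_j2^{2d\alpha j/q}$ in $L^q$, and this is summable. Treat $y$ in the same way. The last bound follows from \eqref{cross}.
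\end{proof}

Combining the lemma with \eqref{cheap}, we see that for every $K$ there is $L$ such that, for $L'\geq L$,
\begin{equation}\label{far}
\big\|\max_{x\in\mathsf B(K)}\big(\hG(-L'e_1,x)^-+\hG(x,L'e_1)^-\big)\big\|_q\le C(K,L').
\end{equation}

\subsection{Existence of highways.}

\begin{prop}\label{highway}
There is $C_*$ with the following property. For every large regular $r$ there are $s\in[1/C_*,C_*]$ and an event $E$, with $\P(E)\geq1/C_*$, depending only on the variables in $\mathsf B(C_*)\cap\{1/C_*\le x_1\le s-1/C_*\}$, such that
$$\E_\Q\big[\hG(0,se_1)\wedge C_*\big]\geq1/C_*.$$
Here $\Q$ is $\P$ conditioned on $E$ and on any finite set of its translates by multiples of the lattice vector $se_1$. In particular $\P(\hG(0,se_1)\geq c)\geq c$.
\end{prop}
\begin{proof}
Suppose not, and take regular scales $r\to\infty$ along which the statement fails with $C_*\to\infty$. Limits along this sequence, and the word ``eventually'', refer to a fixed free ultrafilter.

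{\bf Step 1: A linear bound on all gains.}
Call $(z,g_0)\in\R^d\times\R$ a {\it planted pair} if there are $K,c$ such that, for all $\eps\in(0,1)$,
\begin{equation}\label{pair}
\lim\P\big(\exists x\in\mathsf B(\eps),\ y\in z+\mathsf B(\eps)\colon\hG_{\mathsf B(K)}(x,y)\geq g_0\big)\geq c\eps^{2d}.
\end{equation}
Then $z_1\geq0$ by \eqref{NB}. The {\it free pairs} are $(Ce_1+x,-C')$ with $x\perp e_1$ and $|x|\le1$. The constants are chosen so that $\E\hG^\circ(0,Ce_1+x)^-\le C'$, which is possible by \eqref{cheap}, locality and Lemma \ref{conn}.

Suppose that some convex combination of pairs has displacement in $\R e_1$ and positive gain. Let $\delta$ be small and $\eps=\rho_\delta/2$. By rational approximation we find a finite list of these pairs whose gain per planted pair is at least a constant independent of $\delta$, and whose transversal displacement per planted pair is at most $\eps$.

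Place the pairs one after another. Put a connector of Lemma \ref{conn} before and after each planted pair. The connectors also absorb the transversal error, so the total displacement is some $se_1$. By \eqref{NB} we may restrict the paths in \eqref{pair} to times in $[-2\eps,z_1+2\eps]$, at a loss of $o(1)$. The planted events then depend on disjoint slabs. Let $E$ be their intersection.

The free pairs are unaffected by the conditioning. By locality each connector involves at most $C$ planted events. By H\"older's inequality its mean cost under $\Q$ is at most $C\delta(c\eps^{2d})^{-C/q}$. This tends to $0$ with $\delta$, because $q$ is large. So the proposition holds eventually with a fixed $C_*$, contrary to our assumption.

Hence no such combination exists. The free pairs generate $\R^d/\R e_1$ as a cone. By separation there is a linear form $\psi$ with $\psi(e_1)=0$ and $g_0\le\psi(z)$ for all pairs.

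{\bf Step 2: Tilting.}
Multiply the weight of every path from $x$ to $y$ by $\e^{-r\psi(y-x)}$, and put $\tG(x,y)=\hG(x,y)-\psi(y-x)$. For the rest of the proof all weights are tilted. For all $K$ and $\eta>0$,
\begin{equation}\label{NG}
\lim\P\big(\exists x,y\colon\tG_{\mathsf B(K)}(x,y)\geq\eta\big)=0.
\end{equation}
Otherwise, bisect repeatedly the cube containing $(x,y)$, keeping a fraction $2^{-2d}$ of the limiting probability each time. This would produce a planted pair $(z,\psi(z)+\eta/2)$.

{\bf Step 3: If the bound is attained with positive probability, it is typical.}
Let $\mathcal Z$ be the set of $z$ such that, for each $\eps>0$, eventually some $z'\in z+\mathsf B(\eps)$ has $\|\tG(0,z')^-\|_q\le\eps$. This set is closed and stable under addition. We claim that for $z\notin\mathcal Z$ and any $K$ there is $\eps>0$ with
\begin{equation}\label{atom}
p(\eps):=\lim_{\eta\downarrow0}\ \lim\P\big(\exists x\in\mathsf B(\eps),\ y\in z+\mathsf B(\eps)\colon\tG_{\mathsf B(K)}(x,y)\geq-\eta\big)=0.
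\end{equation}
We may take $K>|z|+1$. Suppose $p(\eps)>0$, and fix $\eta$. Let $\mathcal H$ be the event that the event in \eqref{atom} occurs and the one in \eqref{NG} does not. Eventually $\P(\mathcal H)\geq p(\eps)/2$.

For $u\geq0$ grow a set $S$ from $\mathsf B(\eps)$ as follows. Add a site $y\in\mathsf B(K+1)$ whenever the paths from $\mathsf B(\eps)$ to $y$ that lie in $S$ before their last step have weight at least $\e^{-ur}$. Call the final set $S(u)$. It increases with $u$, and finding it reveals only the variables within $R_0$ of it. Replace these variables by independent copies. The resulting environment $\omega^*$ has law $\P$ and is independent of the revealed data.

If $\omega^*\in\mathcal H$, then $S'=S(u+4\eta)$ meets $z+\mathsf B(\eps)$. Suppose it does not. The set $S^+$ of sites of $\mathsf B(K)$ within $2R_0$ of $S(u)$ lies in $S'$. Split the paths in \eqref{atom} at their last site $y$ in $S^+$, and at the next site $y'$ outside $S'$. In $\omega^*$ the first and last parts each weigh at most $\e^{\eta r}$. So for some $y,y'$ the middle parts weigh at least $\e^{-(3\eta+o(1))r}$. Up to a bounded factor, they have the same weight in $\omega$. By \eqref{super}, $y'$ would have been added to $S'$, a contradiction.

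Thus $S(4k\eta)$ misses $z+\mathsf B(\eps)$ with probability at most $(1-p(\eps)/2)^k$. Take $\eps=\rho_\delta$ and add two connectors. We get
$$\|\tG(0,z+2s_\delta e_1)^-\|_q\le C\eta/p(\eps)+C\delta+o(1).$$
Let $\eta\to0$ and then $\delta\to0$. If $p(\eps)>0$ for all $\eps$, this shows $z\in\mathcal Z$, which proves the claim.

{\bf Step 4: The set $\mathcal Z$ is small.}
The rays contained in $\mathcal Z$ form a closed convex cone $\mathcal C$. On $\mathcal Z$ we have $z_1\geq0$ by \eqref{mass}, and $\psi\le0$ because $\E\Gamma\le C$. Let $\mathcal D$ be a compact subset of $\mathcal Z\cap\{\psi=0\}$. A finite net of $\mathcal D$ and one connector show that, for small $\delta$, eventually $g\le r$ on all of $\mathcal D+s_\delta e_1$.

For $\mathcal D=[0,2]e_1$ this would contradict the definition of $\ell(r)$, so $e_1\notin\mathcal C$. A line in $\mathcal C$ would lie in $e_1^\perp\cap\{\psi=0\}$, and a long segment of it would contradict the definition of $W(r)$. So $\mathcal C$ contains no line. There is thus a linear form $\chi$ of norm one with $\chi(e_1)>0$ and $\chi<0$ on $\mathcal C\setminus\{0\}$.

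If nonzero elements of $\mathcal Z$ tend to $0$, their limiting directions lie in $\mathcal C$. Hence there are $0<c_2\le\rho\le1/4$ such that $\mathcal Z$ is disjoint from
$$\mathcal D_0=\{|z|=\rho,\ \chi(z)\geq-2c_2\}.$$
For a unit cube $Q$, let $H_Q$ be the event that for some $x\in Q$ and some $y$, either
\begin{itemize}
\item $\tG_{x+\mathsf B(K)}(x,y)\geq c_2\eta/2$, or
\item $y-x$ is within $r^{-1/2}$ of $\mathcal D_0$ and $\tG_{x+\mathsf B(K)}(x,y)\geq-2\eta$.
\end{itemize}
By \eqref{NG}, \eqref{atom} and compactness, for every $K$,
\begin{equation}\label{rare}
\lim_{\eta\downarrow0}\ \lim\ \sup_Q\P(H_Q)=0.
\end{equation}

{\bf Step 5: Counting paths.}
Let $C_1$ be large, depending on $\psi$. Let $\Gamma^*(x,y)$ be $\tG$ restricted to paths in $x+\mathsf B(1)$ with levels in $[t(x)-2C_1r,\,t(y)+2C_1r]$. Levels are in lattice units. We cut a path into pieces. A piece starting at $x$ ends at the first site $y$ where $|y-x|\geq\rho$, or $\Gamma^*(x,y)\geq c_2\eta$, or the level is $C_1r$ below its maximum on the piece. Call $(x,y)$ {\it rare} if
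$$\Gamma^*(x,y)\geq c_2\eta,\qquad\mbox{or}\qquad|y-x|\geq\rho,\quad\chi(y-x)\geq-2c_2,\quad\Gamma^*(x,y)\geq-\eta.$$

The {\it score} of $(x,y)$ is the total weight of the pieces from $x$ to $y$, multiplied by $\e^{\eta r\chi(y-x)}$. Looking at the penultimate site, we see that this weight is at most $C\e^{c_2\eta r}$. So every score is at most $\e^{\eta r}$. Pieces ended by the third rule weigh at most $\e^{-r}$: split them at their highest point and use \eqref{mass}. It follows that a pair which is not rare has score at most $C\e^{-c_2\eta r}$.

Put $\ell=\ell(r)$. Consider the paths of length at most $C\ell^5$ from $0$ to $\ell^4e_1$. Each has $k\geq\ell^4$ pieces, and there are $\e^{o(r)k}$ choices of their endpoints. By Lemma \ref{shape} these paths weigh at least $\e^{-\ell^4}$ with high probability. Since $\chi(e_1)>0$, some sequence of endpoints contains at least $c_3k$ rare pairs, where $c_3=c_2/2$.

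Let $L=8C_1/c_3$ and $K=CL$, with $C$ large. For small $\eta$, with high probability every rare pair in this region raises the level by at least $Lr$. Indeed, by \eqref{mass} any other rare pair has lattice length $O(Lr)$. At this length $\Gamma$ is within $o(r)$ of its mean throughout the region, and by locality paths leaving $x+\mathsf B(K)$ are negligible. The existence of such a pair would therefore force $\P(H_Q)\to1$, contradicting \eqref{rare}.

Every piece lowers the level by at most $2C_1r$. Assign $L$ to each rare pair and $-2C_1$ to the others. The sum is at least $c_3kL/2$. Select the pieces at which the partial sums first reach $4L,8L,\dots$. They are rare, there are at least $c_3k/9$ of them, and they are separated by gaps of $2Lr$ in level. So the corresponding events $H_Q$ occur on disjoint sets of variables.

There are at most $3^{dk}$ sequences of cubes and $2^k$ selections. By Reimer's inequality, the probability of all this is at most
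$$\sum_{k\geq\ell^4}(2\cdot3^d)^k\big(\sup_Q\P(H_Q)\big)^{c_3k/9}.$$
The constants $c_3$ and $K$ do not depend on $\eta$. By \eqref{rare} the sum tends to $0$ for small $\eta$. This contradiction proves the proposition.
\end{proof}

Next we show that highways of a smaller scale gain much more per unit length.

\begin{lemma}\label{steep}
Along any sequence of very regular scales $r\to\infty$, with $r_m$ as in \eqref{rm}, the ultrafilter limits
$$M_m=\lim\frac{r_m/\ell(r_m)}{r/\ell(r)}$$
are unbounded in $m$.
\end{lemma}
\begin{proof}
Suppose they are bounded. Since $r'/\ell(r')$ is nonincreasing, we get $\lim h_q(s\ell(r))/r\le Ms$ for some $M$ and all $s\le1$. Up to $o(1)$, the truncated process $Y(s,s')=\hG(se_1,s'e_1)\wedge(s'-s)$ is superadditive. So $\mathsf e(s)=\lim\E Y(0,s)\in[-Ms,0]$ is superadditive, and $\mathsf e(s)/s$ converges to its infimum as $s\downarrow0$.

Fix $k$ and cut $[0,s]$ into $k$ equal parts. Then $Y(0,s)$ exceeds the sum over the parts by a nonnegative variable of mean $o(s)$. That sum has nonpositive mean and, by locality, variance at most $Cs^2/k$. Hence $\lim\E Y(0,s)^+=o(s)$.

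On the other hand, apply Proposition \ref{highway} at scale $r_m$. With probability at least $c$ it gives a gain $cr_m/r$ over a time at most $C_*r_m/r$. Let $s_m>0$ be the limit of this time. For small $\eps$, we obtain $\lim\E Y(0,(1+\eps)s_m)^+\geq c's_m$. Since $s_m\to0$, this is a contradiction.
\end{proof}

\section{Coupling the two phases: proof of Theorem \ref{core}}

We let $r\to\infty$ along very regular scales, and pass to subsequences when convenient. Two paths {\it meet} if they come within lattice distance $2R_0$ of each other.

\subsection{Bottlenecks.}

\begin{lemma}\label{neck}
There are $p,\eps,\delta>0$ and bounded $s,u>0$ such that the following {\it bottleneck event} has probability at least $p$.
\begin{itemize}
\item $\hG^\circ(0,se_1)\geq u$.
\item Take any two sets of paths of length at most $C\ell(r)$ from $\mathsf B(\delta)$ to $se_1+\mathsf B(\delta)$, each of weight at least $\e^{(u-\eps)r}$. Then independent weighted samples from them meet with probability at least $1-1/r$.
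\end{itemize}
\end{lemma}
\begin{proof}
By Proposition \ref{highway}, $\P(\hG(0,s_0e_1)\geq2c_4)\geq2c_4$ for some $c_4>0$ and bounded $s_0$. Let $k$ be large, $\eps=k^{-2}$, and $\varsigma\le1/k$ small. For $0\le j\le k$ put
$$G_j=\hG^\circ(-j\varsigma e_1,(s_0+j\varsigma)e_1).$$
Let $\e^{rG_j^*}$ be the total weight of the paths between the $\delta$-balls around these two points. Use Lemma \ref{conn} and \eqref{NB}. For small $\varsigma$, and then small $\delta$, with probability at least $1-\eps$ the inequality $G_j^*\geq0$ implies $G_{j+1}\geq G^*_j-\eps$.

Put $u_j=2c_4-4j\eps\geq c_4$ and $p_j=\P(G_j\geq u_j)$. Then
$$p_{j+1}\geq\P(G_j^*\geq u_j-3\eps)-\eps\geq p_j-\eps,$$
and $p_j\geq c_4$ for $j\geq1$. Also $p_j\le1-c_5$, with $c_5$ independent of $k$, because $\E\hG\le o(1)$ and $\|\hG^-\|_2\le C$ for these pairs of points. Choose $1\le j<k$ with $p_{j+1}\le p_j+2/k$, and set $s=s_0+2j\varsigma$ and $u=u_j$.

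Take two Poisson processes of paths between the balls, with intensity $w\e^{-(u-2\eps)r}$. Each is nonempty with probability at most $p_j+4/k$. If the second property fails, then with probability $1-o(1)$ they contain two paths that do not meet. By Lemma \ref{soup}, the bottleneck event has probability at least $p_j-(p_j+4/k)^2-o(1)$. This is bounded below for large $k$.
\end{proof}

\subsection{Proof of Theorem \ref{core}.}
Suppose $m_-<m_+$. By Proposition \ref{annealed}, $A$ is unbounded, so sections 4 and 5 apply.

{\bf Step 1: The environment to be inserted.}
Along the axis $\R_+e_1$ lay out, in this order: a free stretch, guide 1, a gap, guide 2, a gap, guide 3, and a free stretch. Let $z$ be the endpoint. The gaps have the length $s$ of Lemma \ref{neck}. Guides 1 and 3 have length one. Guide 2 is long enough to make the bottleneck events of the two gaps independent. The free stretches have a still larger constant length. By locality, we can choose it so that bridges between points near the guides, and the connections \eqref{far} from these points, hardly feel the outside of the slab between $0$ and $z$.

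Fill each guide with consecutive blocks given by Proposition \ref{highway} at scale $r_m$. Let $\zeta$ have law $\P$ conditioned on the events $E$ of all blocks, except for a bounded number at the ends of each guide. This law has density at most $C(m)$. Couple $\zeta$ with an environment $\zeta^0$ of law $\P$ that agrees with it outside the regions on which these events depend. Let $\mathcal T_i$ be the set of sites within $R_0$ of the regions of guide $i$. It lies within $C2^{-m}$ of the axis. With probability at least $p^2$, both bottleneck events hold for $\zeta^0$.

{\bf Step 2: The guides are strong.}
Given $K'$, we can choose $m$ such that the following holds for $\zeta$ with probability at least $1-p^2/10$. Let each of $x,y$ be a site of $\mathcal T_i$ or an end of guide $i$. Then
\begin{equation}\label{guide}
\hG(x,y)\geq\begin{cases}K'&\mbox{if }y_1-x_1\geq\delta/2,\\-\eps/5&\mbox{if $x$ is the left end or $y$ is the right end.}\end{cases}
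\end{equation}
Indeed, there are at most $C4^{\alpha m}$ blocks. In units of $r_m$, their truncated values have mean at least $1/C_*$ and bounded $q$-th moments, and they have finite range of dependence by locality. By the Marcinkiewicz--Zygmund inequality, a sum of $j$ consecutive values is less than $j/2C_*-\lambda$ with probability at most $C\lambda^{-q/2}$. By \eqref{far} at scale $r_m$, the same bound holds for a cost $\lambda$ of joining the sites of a block to the axis. Take $\lambda=\eps r/20r_m\geq\eps2^m/20$ and a union bound. Over a time $\delta/2$ the gain is at least $c\delta M_m-\eps$, so Lemma \ref{steep} gives \eqref{guide}.

{\bf Step 3: Bridges follow the guides.}
A {\it jump} is a path between two sites of $\mathcal T=\mathcal T_1\cup\mathcal T_2\cup\mathcal T_3$ whose interior avoids $\mathcal T$. Up to a bounded factor its weight is the same in $\zeta$ and $\zeta^0$. In $\zeta^0$, the maximum of $\hG(x,y)$ over $x,y$ within distance one of the guides is tight. This follows from \eqref{far}, \eqref{super} and $\E\hG(0,z)^+\le C$. So there is $K$, independent of $m$, such that with probability at least $1-p^2/10$ the jumps between any two sites weigh at most $\e^{Kr}$. We take $K'$ much larger than $K$.

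By \eqref{super}, a bridge uses a jump from $x'$ to $y'$ with probability at most
\begin{equation}\label{jump}
C\cdot(\mbox{weight of the jumps from $x'$ to $y'$})/Z(x',y').
\end{equation}
Work on the intersection $\mathcal E$ of the events of Steps 1--3 with \eqref{NB} for $\zeta$. It has probability at least $p^2/2$. Take any bridge from $\mathcal T_1$ to $\mathcal T_3$, and consider its first jump from $\mathcal T_1$ to $\mathcal T_2\cup\mathcal T_3$. By \eqref{guide} and \eqref{jump}, with probability $1-o(1)$ its endpoints are within $\delta$ of the two ends of the first gap, and the jumps with these endpoints weigh at least $\e^{(u-\eps/2)r}$. Given its endpoints, it is a weighted sample from these jumps.

By Lemma \ref{neck}, two independent bridges from $\mathcal T_1$ to $\mathcal T_3$, with any endpoints, therefore meet during these jumps with probability $1-o(1)$. The same holds at the second gap.

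{\bf Step 4: All bridges are in the same phase.}
Let $a_1<a_2$ be the levels at one third and two thirds of guide 2. For $t(x)<a_1$ and $t(y)\geq a_2$, let $\mathsf p(x,y)$ be the probability that the bridge from $x$ to $y$ in $\zeta$ satisfies
\begin{equation}\label{type}
\Phi(\gamma[\sigma_{a_1},\sigma_{a_2}])\geq\tfrac12(m_-+m_+)(a_2-a_1).
\end{equation}
Away from these two levels, moving $x$ or $y$ by a bounded distance changes $\mathsf p$ by a bounded factor.

Let $x,x'\in\mathcal T_1$ and $y\in\mathcal T_3$, and let $\varrho>0$ satisfy $\mathsf p(x,y)\le\varrho^2$. By the strong Markov property, the bridge from $x$ to $y$ visits $\{\mathsf p(\cdot,y)\geq\varrho\}$ before $\sigma_{a_1}$ with probability at most $\varrho$. By Step 3 and \eqref{NB}, the bridge from $x'$ to $y$ then visits $\{\mathsf p(\cdot,y)\le C\varrho\}$ before $\sigma_{a_1}$ with probability at least $1-\varrho-o(1)$. So $\mathsf p(x',y)\le C\varrho+o(1)$. The same argument at the second gap, with last visits in place of first visits, changes $y$ to any $y'\in\mathcal T_3$. Hence, on $\mathcal E$,
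\begin{equation}\label{same}
\max_{\mathcal T_1\times\mathcal T_3}\mathsf p\le C\big(\min_{\mathcal T_1\times\mathcal T_3}\mathsf p\big)^{1/4}+o(1).
\end{equation}

{\bf Step 5: Conclusion.}
Take either ensemble $\pm$, with $N=\lceil\ell(r)\rceil^{20}$, and sample $(x_a,y_a)$. Insert $\zeta$ at level $a$, with displacement $z$, after translating its origin to $x_a$. On paths of length $O(\ell(r))$ the field $b$ changes weights by a factor $1+o(1)$.

We show that the new polymer visits $\mathcal T_1$ and $\mathcal T_3$. Treat its source $0$ and its target hyperplane as two more points of $\mathcal T$, and divide the weights of paths from and to them by $Z^-(x_a)$ and $Z^+(y_a)$ respectively. With high probability $Z^-(x_a)Z^+(y_a)\geq\e^{-o(r)}Z$, and $T_a$ is tight. If $\zeta^0$ is inserted, Lemmas \ref{insert} and \ref{conn} give $\nu[|\Delta|]\le Cr$. So the rescaled logarithmic weight from source to target is tight from above. By \eqref{super}, \eqref{far} and Lemma \ref{conn}, the same is true for all jumps from the source or to the target. These bounds, and the losses $\hG^\circ$ along the free stretches, do not depend on $m$.

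By \eqref{guide} and \eqref{jump}, a jump over the whole of guide 1 or guide 3 is then negligible. More precisely, for $K'$ large enough, the probability that $\mathcal E$ holds and the new polymer misses $\mathcal T_1$ or $\mathcal T_3$ is at most $p^2/10+o(1)$.

The new environment has density at most $C(m)$ with respect to $\P$. So by Lemma \ref{pure}, with probability $1-o(1)$ the new polymer does not return to $\mathcal T_1$ after $\sigma_{a_1}$, and \eqref{type} holds in the ensemble $+$ and fails in the ensemble $-$. Let $x^\pm$ be its first site in $\mathcal T_1$ and $y^\pm$ its last site in $\mathcal T_3$. Between these visits it is a bridge, which by locality is within $o(1)$ in total variation of the bridge in $\zeta$. Consequently, on the event that these sites exist,
$$\mathsf p(x^-,y^-)\to0\quad\mbox{and}\quad\mathsf p(x^+,y^+)\to1\qquad\mbox{in probability}.$$
We use the same $\zeta$ for both ensembles. With probability at least $p^2/4$, the event $\mathcal E$ holds and all four sites exist. This contradicts \eqref{same}.\qed

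\section{Proofs of the main results}

{\it Proof of Theorem \ref{thm3}:}
Let $\mathsf L$ be a subgradient of $\Lambda$ at $V$, on the space spanned by $\phi$, $t(e)$ and $1$. By \eqref{fLambda}, $b\,\mathsf L(\phi)\le f(b)\mathsf L(t)$ for small $b$ of either sign. Theorem \ref{core} gives $\mathsf L(\phi)=f'(0)\mathsf L(t)$. The same identity for the constant potential, together with $\mathsf L(1)=1$, determines $\mathsf L(t)$. So the subgradient is unique.\qed

\medskip
{\it Proof of Theorem \ref{thm1}:}
Let $\overline H(\theta)>\min\overline H=-J(0)$. We check that $V_\theta=\log\pi+\theta\cdot e$ is massive. For RWRE, Varadhan's formula (\cite{V03}) states that
$$-J(0)=\inf_{\theta'}\ \log\max_{\omega_0\in\Sigma}\sum_e\omega_0(e)\e^{\theta'\cdot e}.$$
So \eqref{massive} holds with $\vartheta=\theta-\theta'$ for a nearly optimal $\theta'$. For conductances, the Gaussian heat kernel bounds (\cite{D99}) give $c|x|^2\le J(x)\le C|x|^2$ near $0$. Hence $\min\overline H=0$ and $\mathcal K=\{0\}$, and \eqref{massive} holds with $\vartheta=\theta$.

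By Theorem \ref{thm3}, $\overline H$ is differentiable on the open set $\{\overline H>\min\overline H\}$. Being convex, it is continuously differentiable there. Let $|x|_1<1$, and suppose that $J$ is affine on $[x,y]$ with $y\neq x$. Take a subgradient $\theta$ of $J$ at the midpoint. Then $x,y\in\partial\overline H(\theta)$, so $\theta$ must minimize $\overline H$. Thus $0$ and $x$ both lie in $\partial\overline H(\theta)$, and $x\in\mathcal K$.\qed

\medskip
{\it Proof of Theorem \ref{thm2}:}
Take $\theta\in\partial J(x)$. Since $x\notin\mathcal K$, $\theta$ does not minimize $\overline H$, so $V_\theta$ is massive. If $\mu$ is a minimizer in \eqref{contr}, then for every potential $\phi$ and every $b$,
$$
\Lambda(V_\theta+b\phi)\geq\theta\cdot x+b\langle\phi,\mu\rangle-J(x)=\Lambda(V_\theta)+b\langle\phi,\mu\rangle.
$$
By Theorem \ref{thm3} this determines $\langle\phi,\mu\rangle$. Potentials are dense among continuous functions, so $\mu=\mu_x$ is unique.

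We may assume that $\mathcal U$ is open. By compactness and lower semicontinuity, for small $\delta$ the infimum of $\mathfrak I^{\star\star}$ over $\{\mu\notin\mathcal U\colon|\xi(\mu)-x|\le\delta\}$ exceeds $J(x)$. Apply the large deviation upper bound to this closed set, and the lower bound to the conditioning event.\qed

\end{document}
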